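\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{para}[equation]{\bf}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\V}{{\mathscr V}}
\newcommand{\N}{{\mathscr N}}
\newcommand{\PP}{{\mathscr P}}
\newcommand{\DD}{{\mathscr D}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ov}{\overline}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
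\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Hr}{{\rm H}}
\newcommand{\Kr}{{\rm K}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\res}{{\rm res}}
\newcommand{\Art}{{\rm Art}}

\begin{document}

\title[Galois structure in weight one]{Galois structure in weight one\\
and fields tamely ramified at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the Steinitz class of the weight one coherent cohomology of
the modular curve $X(p)$ with coefficients in a cuspidal representation of
$\SL_2(\F_p)$. It consists of a quadratic Stickelberger element and two corrections
that come from the elliptic points. As an application, we prove that for a set of
primes $p$ of density one there is a nonsolvable Galois extension of $\Q$ which is
ramified only at $p$ and is tamely ramified there.
\end{abstract}

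\maketitle

\tableofcontents

\section{Introduction}

Suppose that a finite group acts on a projective scheme over $\Z$. The cohomology
of an equivariant coherent sheaf then has an Euler characteristic in a class group.
One would like to compute this class, and to know what arithmetic it governs.

For tame covers much is known about the first problem. The de Rham complex is
treated in \cite{Ch,CEPT} and abelian groups in \cite{CPT}. For arbitrary groups
acting on arithmetic surfaces, Pappas \cite{Pa} shows under mild regularity
assumptions that the class is determined, up to $2$- and $3$-power torsion, by the
completions at the ramified primes. The introduction of \cite{Pa} also recalls a
result on the second problem. Chinburg, Pappas and Taylor found that for
subcovers of $X_1(p)\to X_0(p)$ the class is given by a quadratic Stickelberger
element, and that it can be nonzero. Assuming an equivariant Birch and
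Swinnerton-Dyer conjecture, they deduced that a Mordell--Weil group or a
Tate--Shafarevich group must then be nontrivial \cite[Theorem 1.3, Cor.~1.5]{CPT}.

Here we obtain an unconditional existence theorem from a nonzero Euler
characteristic. The objects that it produces are number fields.

\begin{Definition}
A {\rm tame $p$-field} is a finite Galois extension of $\Q$ which is at most tamely
ramified at $p$ and is unramified at every other prime number.
\end{Definition}

If wild ramification is allowed, then for every $p$ there is a nonsolvable Galois
extension of $\Q$ ramified only at $p$. For $p\geq 11$ this comes from modular forms
of level one \cite{Se}. For $p\leq 7$ it was conjectured by Gross and proved in
\cite{De,DGV,Di}. The tame case is harder, since the mod $p$ representation of a
modular form is tame at $p$ only exceptionally. Harbater \cite{Ha} showed that for
$p<23$ every tame $p$-field lies in $\Q(\zeta_p)$. Nonsolvable examples have been
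found by computation, see Jones and Roberts \cite{JR}, but we know of no earlier
result that gives them for a positive proportion of primes.

\begin{thm}\label{main1}
Let $M\geq 5$ be an integer. For all primes $p$ outside a set of natural density
zero, there are at least $M$ distinct tame $p$-fields, each with Galois group
$\PSL_2(\F)$ or $\PGL_2(\F)$ for some finite field $\F$ of characteristic greater
than $M$. In particular, the tame fundamental group of ${\rm Spec}\,\Z[1/p]$ is not
prosolvable for a set of primes $p$ of density one.
\end{thm}

We next describe the Euler characteristic. Let $p\geq5$ and $G=\SL_2(\F_p)$. Let
$\theta$ be a complex character of $\F_{p^2}^*$ with $\theta(-1)=-1$, whose
restriction to the norm one subgroup $\mu_{p+1}$ has order $m>2$. Let $K$ be the
field generated by the $12p$-th roots of unity and the values of $\theta$. Put
$\O=\O_K[1/6]$ and $\O_0=\Z[1/6,\zeta_{12p}]$, and set
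\[
\ov\Cl={\rm coker}\big(\Cl(\O_0)\to\Cl(\O)\big)\otimes\Z[1/\#G].
\]
The cuspidal representation attached to $\theta$ and the cover $X(p)\to X(1)$ give
a vector bundle $\V$ of rank $p-1$ on the compactified moduli stack $\M$ of elliptic
curves over $\O$ (see \S\ref{sheaves}). Let $\omega$ be the Hodge bundle and let
$\ov\chi(\M,\omega\otimes\V)\in\Cl(\O)$ be the class of the determinant of
${\rm R}\Gamma(\M,\omega\otimes\V)$.

Modulo a prime $\fP$ of $\O$ above $p$, the character $\theta|\mu_{p+1}$ becomes
$z\mapsto z^a$ for an odd integer $a=a_\fP$ with $0<a<p+1$. This integer is well
defined up to $a\leftrightarrow p+1-a$. For $n\in\{4,6\}$, put $\chi_n(a)=\pm1$ if
$a\equiv\pm1\bmod n$ and $\chi_n(a)=0$ otherwise. Put $\kappa_n(a)=1-2/n$ if
$a\equiv 1\bmod n$ and $\kappa_n(a)=-2/n$ otherwise. Define
\[
J_n(a)=\begin{cases}
\kappa_n(a)&\text{if }p\equiv1\bmod n,\\
\chi_n(a)\big(1-\frac a{p+1}\big)-\kappa_n(a)&\text{if }p\equiv-1\bmod n,
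\end{cases}
\]
\[
e(a)=-\frac{a(p+1-a)}{24(p+1)}+\frac{J_4(a)}4+\frac{J_6(a)}3 .
\]
Then $e(a)=e(p+1-a)$.

\begin{thm}\label{main2}
In $\ov\Cl$ we have
\[
\ov\chi(\M,\omega\otimes\V)=(p-1)\sum\nolimits_{\fP|p}e(a_\fP)\,[\fP].
\]
\end{thm}

Let us outline the arguments. The cover $X(p)\to X(1)$ is wildly ramified at $p$
and is also ramified along the cusps, so the theorems of \cite{CPT,Pa} do not apply.
We follow their principle of localizing at the bad fibers. The term of $e(a)$ which
is quadratic in $a$ is the analogue of the Stickelberger element of \cite{CPT}. It
arises from a module of finite length at the supersingular points, which we compute
by the invariant theory of $\SL_2(\F_p)$. The other two terms come from the elliptic
curves with extra automorphisms.

The bundle $\omega\otimes\V$ is its own Serre dual. If its class is nonzero, it must
therefore have a nonzero section modulo some prime, of residue characteristic $\ell$
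say. When $\ell\neq p$ this gives a mod $\ell$ modular form of weight one, whose
Galois representation is unramified at $\ell$. Such forms need not lift to
characteristic zero; examples were computed by Mestre, Buzzard \cite{Bu} and
Schaeffer \cite{Sch}, who used them to exhibit fields ramified at one prime. When
$\ell=p$, our choice of $\V$ ensures that we get a nonordinary form of level one,
whose representation is tame at $p$. We use cuspidal representations, in place of the
Nebentypus characters of \cite{CPT}, because this excludes Eisenstein congruences.

It remains to show that the class is nonzero for suitable $\theta$. We test it
against unramified extensions of $K$ that come from ring class fields of real
quadratic fields $\Q(\sqrt D)$. These are available for almost all $p$. They do not
detect the quadratic term, but the term $J_4$ contributes the class number of
$\Q(\sqrt{-D})$, and this is enough.

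The method does not reach all large $p$, since it needs suitable prime factors of
$p+1$. It does not identify the field $\F$, and it does not decide whether $\ell=p$.

\section{Cuspidal representations and Euler characteristics}

We keep the notation $p$, $G$, $\theta$, $m$, $K$, $\O$, $\O_0$ of the introduction.
Write $\zeta=\zeta_p$ and $\varpi=\zeta-1$. The extension $K/\Q(\zeta)$ is
unramified at $p$, so $(\varpi)=\prod_{\fP|p}\fP$. Note that $\#G=p(p^2-1)$ is
divisible by $6$.

\subsection{Steinitz classes}

\begin{para}
Let $\cl:\Kr_0(\O)\to\Cl(\O)$ be given by the determinant. Thus
$\cl(\O/\mathfrak a)=-[\mathfrak a]$, and if $A\subset A'$ are lattices with index
ideal $\mathfrak a$, then $\cl(A)=\cl(A')+[\mathfrak a]$. For a coherent sheaf
$\mathscr F$ on a projective $\O$-scheme $Z$, or on $Z=\M$, we put
$\ov\chi(Z,\mathscr F)=\sum_i(-1)^i\cl\,\Hr^i(Z,\mathscr F)$. If $(Z,\mathscr F)$ is
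obtained by base change from $\O_0$, this class vanishes in $\ov\Cl$.
\end{para}

\subsection{Two lattices}

\begin{para}\label{kirillov}
Let $\sigma$ be the cuspidal representation of $\GL_2(\F_p)$ over $K$ attached to
$\theta$, and let $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. We
recall its Kirillov model \cite{PS}. There is a basis $(\delta_t)_{t\in\F_p^*}$ with
$u\delta_t=\zeta^t\delta_t$. The matrices ${\rm diag}(*,1)$ permute this basis simply
transitively, the center acts through $\theta$, and the Weyl element acts by a matrix
with entries in $\O[1/p]$. On a noncentral element of $G$ with eigenvalues
$z^{\pm1}\neq\pm1$, the character of $\sigma$ is $0$ if $z\in\F_p^*$ and is
$-\theta(z)-\theta(z^{-1})$ if $z\in\mu_{p+1}$. Since $m>2$, the restriction of
$\sigma$ to $G$ is irreducible.

Put $\Lambda=\bigoplus_t\O\delta_t$. This lattice is stable under the upper triangular
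matrices, and $\Lambda[1/p]$ is stable under $\GL_2(\F_p)$. Let $b_0\subset\F_p^2$ be
the line fixed by $u$. For a line $b=gb_0$ with $g\in G$, put $\Lambda_b=g\Lambda$ and
$U_b=g\langle u\rangle g^{-1}$.

The dual of $\sigma$ is $\sigma\otimes(\theta^{-1}\circ\det)$. The resulting
$G$-invariant bilinear form on $\sigma$ pairs $\delta_t$ only with $\delta_{-t}$, and
the values $\langle\delta_t,\delta_{-t}\rangle$ differ from each other by roots of
unity. We scale the form so that it is perfect on $\Lambda$, hence on every
$\Lambda_b$.
\end{para}

\begin{para}
Given $\fP|p$, let $k$ be an algebraic closure of its residue field, and let $W$ be
the ring of integers of the maximal unramified subextension of $K_\fP/\Q_p$. Then
$\O_\fP=W[\zeta]$. Put $V=\F_p^2\otimes k$, $V_n={\rm Sym}^nV$ and $V_{-1}=0$.
\end{para}

\begin{lemma}\label{lattice}
There is a $\GL_2(\F_p)$-stable $\O$-lattice $\Omega\supset\Lambda$, with
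$\Omega[1/p]=\Lambda[1/p]$, that has the following properties at each $\fP|p$.

a) $\Omega_\fP=\Omega_W\otimes_W\O_\fP$ for a stable $W$-lattice $\Omega_W$, which has
a basis $v_0,\dots,v_{p-2}$ such that $\Lambda_\fP=\bigoplus_j\O_\fP\,\varpi^jv_j$.

b) The only nonzero $u$-stable subspaces of $\ov\Omega=\Omega_W\otimes_Wk$ are the
$\langle v_0,\dots,v_j\rangle$.

c) For one of the two choices of $a=a_\fP$ there is an exact sequence of $k[G]$-modules
\[
0\to V_\alpha\to\ov\Omega\to V_\beta\to0,\qquad \alpha=a-2\geq1,\quad\beta=p-1-a\geq-1 .
\]
The matrix ${\rm diag}(z,z^{-1})$ acts on the $j$-th graded piece of the flag in (b) by
$z^{\alpha-2j}$.
\end{lemma}

\begin{proof}
It is enough to define $\Omega$ at each $\fP$. The character of $\sigma$ has values in
$W$, and $\sigma$ occurs once in the permutation representation on the cosets of
${\rm diag}(*,1)$. So $\sigma$ can be realized over $W[1/p]$. Choose a stable
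$W$-lattice $\Omega_W$, and identify $\Omega_W\otimes K_\fP$ with
$\sigma\otimes K_\fP$ in such a way that $\delta_1$ is primitive in
$\Omega_\fP:=\Omega_W\otimes\O_\fP$. Then every $\delta_t$ is primitive.

Let $\Phi_p$ be the cyclotomic polynomial. The module $\Omega_W$ is torsion free of
rank one over the discrete valuation ring $W[u]/\Phi_p(u)$, so it has a generator $v$.
Put $v_j=(u-1)^{p-2-j}v$. This gives (b). Up to a unit,
\[
\delta_t=\prod\nolimits_{t'\neq t}\big((u-1)-c_{t'}\varpi\big)\cdot v,
\qquad c_{t'}=(\zeta^{t'}-1)/\varpi\equiv t'\bmod\varpi .
\]
The $c_{t'}$ are distinct modulo $\varpi$. By Lagrange interpolation, these $p-1$
products are an $\O_\fP$-basis of the binary forms of degree $p-2$ in $u-1$ and
$\varpi$. This gives (a).

By the character values in \ref{kirillov}, $\ov\Omega$ has the same Brauer character
as $V_{a-2}\oplus V_{p-1-a}$. Its socle is simple by (b), and the substitution
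$a\mapsto p+1-a$ exchanges the two factors. This gives the exact sequence. The last
assertion follows because $\beta\equiv\alpha-2(\alpha+1)\bmod p-1$.
\end{proof}

From now on $a_\fP$ is chosen as in (c). For each line $b$ we pick $g\in G$ with
$b=gb_0$ and put $v_{b,j}=gv_j$.

\subsection{Sheaves on modular curves}\label{sheaves}

\begin{para}\label{KM}
Since $6$ is invertible, $\M$ is the weighted projective line over $\O$ with
coordinates $E_4$, $E_6$, and $\omega=\O_\M(1)$. We denote the cusp by $\infty$. The
dualizing sheaf is $\omega^2(-\infty)$.

Let $\pi:\Y\to\M$ be the compactified moduli stack of pairs $(E,\phi)$, where
$\phi:\F_p^2\to E[p]$ is a Drinfeld basis with Weil pairing $\zeta$. The group $G$ acts
on the right by $\phi\mapsto\phi\circ g$. We use the following facts from
\cite[Chapters 5, 9, 10 and Theorem 13.7.6]{KM}.
\begin{itemize}
\item[(i)] $\Y$ is regular, and smooth over $\O[1/p]$. The map $\pi$ is finite and flat
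of degree $\#G$, and is a $G$-torsor away from $p$ and $\infty$.
\item[(ii)] The fiber at $\fP|p$ is reduced. Its components are smooth curves $C_b$,
indexed by the lines $b\subset\F_p^2$ and defined by $\phi(b)=0$. They meet only at the
supersingular points, and all of them pass through each such point. There is one such
point over each supersingular geometric point of $\M$.
\item[(iii)] The cusps are disjoint sections, permuted transitively by $G$. Along one
of them the completion of $\Y$ is given by $\O[[q^{1/p}]]$ and the Tate curve with
basis $(\zeta,q^{1/p})$. This cusp meets $C_{b_0}$, and $u$ multiplies $q^{1/p}$ by
$\zeta$.
\end{itemize}
All these objects are defined over $\O_0$, provided we take the union of the $C_b$
over all $\fP$. Let $\mathscr I_b$ be the ideal sheaf of this union.
\end{para}

\begin{para}
Let $\N_b\subset\Omega\otimes\O_\Y$ be the sheaf of sections that lie in
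$\Lambda_b\otimes\O_\Y$ at the generic points of the curves $C_b$. Near the fiber at
$\fP$ it equals $\bigoplus_j\mathscr I_b^{\,j}v_{b,j}$, by Lemma \ref{lattice} (a) and
(ii). Put $\N=\bigcap_b\N_b$. We have an exact sequence
\begin{equation}\label{fourterm}
0\to\N\to\Omega\otimes\O_\Y\xrightarrow{\ \res\ }\PP\to\DD\to0,
\qquad \PP\simeq\bigoplus_b\bigoplus_{j=0}^{p-2}\O_\Y/\mathscr I_b^{\,j},
\end{equation}
in which $\DD$ is supported at the supersingular points. The sheaf $\N$ is
$G$-equivariant. It is reflexive, hence locally free. The form of \ref{kirillov} is
perfect on $\N$, because this holds in codimension one. We define
\[
\V=(\pi_*\N)^G .
\]
A section of $\omega^w\otimes\V$ is thus a $\sigma$-valued modular form $\mathbf f$ of
weight $w$ with $\mathbf f(E,\phi\circ g)=g^{-1}\mathbf f(E,\phi)$.
\end{para}

\begin{prop}\label{bundle}
a) $\V$ is locally free. Over $\O[[q]]$ it has the basis $q^{t/p}\delta_{-t}$,
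$0<t<p$.

b) The map $\pi^*\V\to\N$ is injective, and is an isomorphism away from the cusps. Its
cokernel is obtained by base change from $\O_0$.

c) $\V^\vee\simeq\V(\infty)$.
\end{prop}

\begin{proof}
The sheaf $\V$ is the kernel of a map between locally free sheaves on a regular stack
of dimension two, so it is locally free. By (iii), its pull-back to $\O[[q]]$ is the
module of $u$-invariants in $\Lambda\otimes\O[[q^{1/p}]]$. This gives (a). It also
shows that the cokernel in (b) is $\bigoplus_t\O[[q^{1/p}]]/(q^{t/p})$ along each cusp.
Every component of every fiber of $\Y$ meets a cusp, so the determinant of
$\pi^*\V\to\N$ vanishes on no vertical divisor. By (i), the only horizontal divisors on
which it vanishes are the cusps. This gives (b). The form on $\N$ descends to $\V$, and
by (b) it is perfect away from $\infty$. It pairs the basis in (a) with itself into $q$
times an invertible matrix. This gives (c).
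\end{proof}

\begin{cor}\label{section}
Suppose that $\ov\chi(\M,\omega\otimes\V)$ is not in the subgroup of $\Cl(\O)$
generated by the primes of residue characteristic at most $M$. Then
$\Hr^0(\M_{\O/\fl},\omega\otimes\V)\neq0$ for some prime $\fl$ of residue
characteristic $\ell>M$.
\end{cor}

\begin{proof}
By Proposition \ref{bundle} (c) and Serre duality, $h^0=h^1$ for $\omega\otimes\V$ on
every fiber. If $h^0=0$ whenever $\ell>M$, then the perfect complex
${\rm R}\Gamma(\M,\omega\otimes\V)$ is supported at the remaining primes, and its class
lies in the subgroup that they generate.
\end{proof}

\section{Localization at the supersingular points}

In this section we fix $\fP|p$, and with it $k$, $a$, $\alpha$, $\beta$. We put
\[
d_i=\alpha+i(p-1),\qquad I=\{0,1,\dots,p-1\}\smallsetminus\{\alpha+1\}.
\]

\subsection{A graded module}

\begin{para}
Let $S={\rm Sym}(V)=k[x,y]$, where $x,y$ is the standard basis of $\F_p^2$. Choose a
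generator $x_b$ of each line $b$. The product $\Delta=\prod_bx_b$ is a scalar multiple
of the Dickson invariant $x^py-xy^p$. Let $A$ be a $k[G]$-module whose nonzero
$U_b$-stable subspaces form a full flag $A_{b,0}\subset A_{b,1}\subset\cdots$. We set
\[
N(A)=\bigcap\nolimits_b\sum\nolimits_jx_b^jS\otimes A_{b,j}\ \subset\ S\otimes A .
\]
This is a graded reflexive $S$-module, stable under $G$.
\end{para}

\begin{lemma}\label{graded}
The module $N(\ov\Omega)$ has a basis $(\ov f_i)_{i\in I}$ with $\ov f_i$ homogeneous
of degree $d_i$. Each $\ov f_i$ is $G$-invariant modulo $\sum_{i'<i}S\ov f_{i'}$.
\end{lemma}

\begin{proof}
The $G$-invariant elements $x\otimes y-y\otimes x$ and $x^p\otimes y-y^p\otimes x$ lie
in $N(V)$. Their determinant is a scalar multiple of $\Delta$. Hence they form a basis
of $N(V)$ at every prime of height one, and so they form a basis. For $n<p$ we have
$N(V_n)={\rm Sym}^nN(V)$, as one again checks at the primes of height one. Therefore
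$N(V_n)$ is free, with generators in the degrees $n+i(p-1)$ for $0\leq i\leq n$.

Since $V_\alpha=\ov\Omega_{b,\alpha}$ for every $b$, the sequence
\[
0\to N(V_\alpha)\to N(\ov\Omega)\to\Delta^{\alpha+1}N(V_\beta)\to0
\]
gives an exact sequence of vector bundles on ${\rm Proj}\,S$. The first bundle is the
sum of the $\O(-d_i)$ for $0\leq i\leq\alpha$. Since
$(\alpha+1)(p+1)+\beta=d_{\alpha+2}$, the last is the sum of the $\O(-d_i)$ for
$\alpha+2\leq i\leq p-1$. The extension splits, because a line bundle of positive degree
on ${\mathbb P}^1$ has no $\Hr^1$. A graded reflexive module is determined by its
bundle, and the first claim follows. The $d_i$ are distinct and $G$ has no nontrivial
character, so $G$ acts trivially on $N(\ov\Omega)/(x,y)N(\ov\Omega)$. This gives the
second claim.
\end{proof}

\subsection{The local module}

\begin{para}\label{localring}
Let $(R,\fm)$ be the completed strict local ring of $\Y$ at a supersingular point over
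$k$, with underlying curve $E_0$. By the Serre--Tate theorem, $R$ is the deformation
ring of the formal group $\widehat E_0$ with a Drinfeld basis. If $T$ is a coordinate
on the universal formal group, then $T(\phi(x))$ and $T(\phi(y))$ are regular
parameters \cite[\S5.3]{KM}. Thus $\gr R=S$, compatibly with $G$. The ideal
$\mathscr I_bR$ is generated by $T(\phi(x_b))$, whose initial form is $x_b$.

The group ${\rm Aut}(\widehat E_0)$ acts $W$-linearly on $R$ and preserves the ideals
$\mathscr I_bR$. It contains a cyclic group $\Gamma$ of order $p^2-1$ that acts
faithfully on ${\rm Lie}\,E_0$. The tangent space of $R$ is
${\rm Hom}(\F_p^2,{\rm Lie}\,E_0)$. So $\Gamma$ acts on $\fm^d/\fm^{d+1}$ by $\tau^d$,
where $\tau$ is a character of order $p^2-1$.
\end{para}

\begin{prop}\label{local}
a) The module $\N\otimes R$ has a basis $(f_i)_{i\in I}$, where
$f_i\in\fm^{d_i}\otimes_W\Omega_W$ has initial form $\ov f_i$.

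b) The length of $\DD\otimes R$ is $\frac12p(p-1)\,a(p+1-a)+\lambda_0$, where the
integer $\lambda_0$ depends only on $p$.
\end{prop}

\begin{proof}
Put $P=\PP\otimes R$ and give $R\otimes_W\Omega_W$ and $P$ the $\fm$-adic filtrations.
The map $\res$ is equivariant for $\Gamma$, acting through $R$. The kernel of $\gr\res$
is $N(\ov\Omega)$. Its cokernel has finite length, and by Lemma \ref{graded} it has
Hilbert series
\[
h(X)=\frac{\sum_{i\in I}(X^{d_i}-1)-(p+1)\sum_{j=0}^{p-2}(X^j-1)}{(1-X)^2}.
\]
This is a polynomial of degree less than $p^2-1$. By completeness, $\res$ maps
$\fm^d\otimes\Omega_W$ onto $\fm^dP$ for all $d\geq p^2-1$.

Let $\ov f\in N(\ov\Omega)$ be homogeneous of degree $d$. Lift it to an element
$f\in\fm^d\otimes\Omega_W$ on which $\Gamma$ acts by $\tau^d$. Then $\res(f)$ lies in
$\fm^{d+1}P$ and has character $\tau^d$, so it lies in $\fm^{d+p^2-1}P$. We can
therefore change $f$ by an element of $\fm^{d+p^2-1}\otimes\Omega_W$ so that
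$\res(f)=0$. Hence the initial forms of the elements of $\N\otimes R$ are exactly the
homogeneous elements of $N(\ov\Omega)$. This gives (a). It also shows that $\res$ is
strict for the filtrations, so the length of its cokernel is
\[
h(1)=\sum_{i\in I}\binom{d_i}2-(p+1)\sum_{j=0}^{p-2}\binom j2 .
\]
Since $h$ is a polynomial, $\sum_Id_i=(p+1)\sum_jj$ depends only on $p$. Up to terms
that depend only on $p$,
\[
\sum\nolimits_{I}d_i^2=p\alpha^2+p(p-1)^2\alpha-(p\alpha+p-1)^2=p(p-1)\,\alpha\beta .
\]
Finally $\alpha\beta=a(p+1-a)-2(p-1)$, and (b) follows.
\end{proof}

\section{The Riemann--Roch formula}

For odd $w\in\Z$, let $c_w$ be the image of $\ov\chi(\M,\omega^w\otimes\V)$ in
$\ov\Cl$. We first compute a weighted sum of the $c_w$, and then their differences.

\subsection{The main identity}

\begin{prop}\label{average}
We have
\[
c_1+3c_{-1}+4c_{-3}+3c_{-5}+c_{-7}
=-(p-1)\sum_{\fP|p}\frac{a_\fP(p+1-a_\fP)}{2(p+1)}\,[\fP].
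\]
\end{prop}

\begin{proof}
Let $X$ be the compactified modular curve over $\O$ with full level $3$ structure and
fixed Weil pairing. It is ${\mathbb P}^1_\O$, with $\omega=\O_X(1)$, and $X\to\M$ is
finite, flat, and \'etale away from $\infty$. The direct image of $\O_X$ is a sum of
line bundles $\omega^{-d}$, with multiplicities given by the coefficients of
\[
\frac{(1-t^4)(1-t^6)}{(1-t)^2}=1+2t+3t^2+4t^3+4t^4+4t^5+3t^6+2t^7+t^8 .
\]
Since $\theta(-1)=-1$, the bundle $\omega^w\otimes\V$ has no cohomology for even $w$.
So the left side of the identity is $\ov\chi(X,\omega\otimes\V)$.

Let $Z\subset X$ be a cusp. In $\Kr_0(X)$ we can write $[\V]=y_0[\O_X]+y_1[\O_Z]$ with
$y_0,y_1\in\Kr_0(\O)$. Restricting to $Z$ and using Proposition \ref{bundle} (a) gives
$y_0=(p-1)[\O]$. Put $Y=\Y\times_\M X$. This scheme is finite and flat of degree $\#G$
over $X$, and is defined over $\O_0$. It follows that in $\ov\Cl$
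\[
\ov\chi(X,\omega\otimes\V)=\cl(y_1),\qquad\ov\chi(Y,\pi^*\V)=\#G\cdot\cl(y_1).
\]

Now pull back (\ref{fourterm}) along the flat map $Y\to\Y$. We have
$\Omega/\Lambda\simeq\bigoplus_j\O/(\varpi^j)$, so $\Omega$ is free. The sheaves $\PP$
and $\N/\pi^*\V$ come from $\O_0$. Hence $\ov\chi(Y,\pi^*\V)=\ov\chi(Y,\DD)$ in
$\ov\Cl$. The Hasse invariant has degree $p-1$ on $X$ and has simple zeros, so there
are $p-1$ supersingular geometric points on the fiber of $Y$ at $\fP$. By Proposition
\ref{local} (b), and because $\sum_\fP[\fP]=0$,
\[
\ov\chi(Y,\DD)=-(p-1)\cdot\frac{p(p-1)}2\sum\nolimits_\fP a_\fP(p+1-a_\fP)\,[\fP].
\]
Dividing by $\#G=p(p^2-1)$ gives the result.
\end{proof}

\subsection{The elliptic points}

\begin{para}
Let $E$ be the curve $y^2=x^3-x$ if $n=4$, and $y^2=x^3-1$ if $n=6$. Its automorphism
group over $\O$ is cyclic of order $n$. We fix a generator $\epsilon$, and use the same
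letter for the root of unity by which it acts on ${\rm Lie}\,E$. The classifying stack
of this group is the divisor $E_6=0$ of $\M$ if $n=4$, and $E_4=0$ if $n=6$. For odd
$w$, let $A_n(w)$ be the module of $\epsilon$-invariants in the fiber of
$\omega^w\otimes\V$ at $E$. Up to isomorphism it depends only on $w\bmod n$.
Multiplication by $E_4$ and by $E_6$ gives
\begin{equation}\label{steps}
c_w-c_{w-4}=\cl\,A_6(w),\qquad c_w-c_{w-6}=\cl\,A_4(w).
\end{equation}
By Proposition \ref{bundle} (c), $A_n(-w)$ is dual to $A_n(w)$. In particular,
$\cl\,A_6(3)=0$ in $\ov\Cl$.
\end{para}

\begin{prop}\label{elliptic}
We have $2\,\cl\,A_n(1)=(p-1)\sum_{\fP|p}J_n(a_\fP)\,[\fP]$ in $\ov\Cl$.
\end{prop}

\begin{proof}
Let $\O'$ be the integral closure of $\O$ in $K(E[p])$. The degree of this extension
divides $\#G$, so we may check the identity in $\Cl(\O')\otimes\Z[1/\#G]$. Choose a
basis $\phi$ of $E[p]$ with pairing $\zeta$. By Proposition \ref{bundle} (b), the fiber
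of $\V$ at $E_{\O'}$ is the fiber $A$ of $\N$ at $(E,\phi)$. This is a sublattice of
$A'=\Omega\otimes\O'$, equal to $A'$ away from $p$. The automorphism $\epsilon$ acts on
it through $g=\phi^{-1}\epsilon\phi\in G$, and on $\omega$ through $\epsilon^{-1}$.

Thus $A_n(w)\otimes\O'$ is isomorphic to the $\epsilon^w$-eigenspace of $g$ on $A$. Let
$\mathfrak a_w$ be its index ideal in the $\epsilon^w$-eigenspace on $A'$. Since $g$ is
conjugate to $g^{-1}$ in $\GL_2(\F_p)$, the eigenspaces of $A'$ for $\epsilon$ and
$\epsilon^{-1}$ are isomorphic. Therefore
\[
2\,\cl\,A_n(1)=\cl\,A_n(1)-\cl\,A_n(-1)=[\mathfrak a_1]-[\mathfrak a_{-1}].
\]
Let $\mathfrak Q$ be a prime of $\O'$ above $\fP$, with valuation ${\rm val}$
normalized by ${\rm val}(p)=1$. We have to show that
${\rm val}(\mathfrak a_1/\mathfrak a_{-1})=J_n(a)$, where $a=a_\fP$.

We work over the completed strict henselization at $\mathfrak Q$. In both cases below
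we find a nonunit $\xi$, a basis $(e_i)$ of $A'$, and strictly increasing integers
$\nu_i$, such that $(\xi^{\nu_i}e_i)$ is a basis of $A$. The flag spanned by the $e_i$
modulo $\mathfrak Q$ consists of the images of the lattices $A'\cap\xi^{-\nu}A$, so it
is stable under $g$. Suppose that $g$ acts on its $i$-th graded piece by
$\epsilon^{w_i}$. Projecting each $e_i$ to the $\epsilon^{w_i}$-eigenspace gives another
basis with the same properties. Hence
\[
{\rm val}(\mathfrak a_1/\mathfrak a_{-1})={\rm val}(\xi)\sum\nolimits_i\chi_n(w_i)\,\nu_i .
\]
We will also use two identities, valid when $n/2$ divides $N$, which one checks on a
single period:
\begin{equation}\label{period}
\sum_{j=0}^{N-1}\chi_n(\alpha-2j)=0,\qquad\sum_{j=0}^{N-1}j\,\chi_n(\alpha-2j)=N\kappa_n(a).
\end{equation}

Suppose that $p\equiv1\bmod n$. Then $E$ has ordinary reduction, and $(E,\phi)$ meets a
single component $C_b$. So $A=\Lambda_b\otimes\O'$ at $\mathfrak Q$, and we take
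$\xi=\varpi$, $e_j=v_{b,j}$ and $\nu_j=j$. The group $\phi(b)$ is the $p$-torsion of a
formal group of height one, so $g$ acts on $b$ by $\epsilon\bmod\mathfrak Q$. Lemma
\ref{lattice} (c) gives $w_j=\alpha-2j$. By (\ref{period}) with $N=p-1$, the valuation
is $\kappa_n(a)$.

Suppose that $p\equiv-1\bmod n$. Then $E$ has supersingular reduction. As $E$ is defined
over $\Z_p$, its nonzero $p$-torsion points all have valuation $1/(p^2-1)$. Let $\xi$ be
an element of this valuation. The map
$z:v\mapsto T(\phi(v))/\xi\bmod\mathfrak Q$ is additive and injective on $\F_p^2$. It is
therefore a $k$-point of ${\rm Spec}\,S$ at which $\Delta\neq0$, and it satisfies
$z\circ g=\epsilon z$. By Proposition \ref{local} (a), the vectors
$e_i=\xi^{-d_i}f_i(E,\phi)$ lie in $A'$ and reduce to the $\ov f_i(z)$. These form a
basis because $\Delta(z)\neq0$. So $\nu_i=d_i$. By Lemma \ref{graded}, modulo the
earlier basis vectors,
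\[
\ov f_i(z)\equiv g\,\ov f_i(z\circ g)=\epsilon^{d_i}g\,\ov f_i(z).
\]
Thus $w_i=-d_i$. We have $d_i\equiv\alpha-2i\bmod n$, so (\ref{period}) with $N=p+1$
gives $\sum_{i=0}^p\chi_n(d_i)d_i=(p^2-1)\kappa_n(a)$. The two indices outside $I$ are
$p$ and $\alpha+1$, with $d_p\equiv a$ and $d_{\alpha+1}\equiv-a\bmod n$. Together they
contribute $\chi_n(a)(p-1)(p+1-a)$. The valuation is therefore
\[
-\frac1{p^2-1}\sum_{i\in I}\chi_n(d_i)d_i=\chi_n(a)\Big(1-\frac a{p+1}\Big)-\kappa_n(a).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $\gamma_n=\cl\,A_n(1)$. By (\ref{steps}) we have $c_{-3}=c_{-7}=c_1-\gamma_6$,
$c_{-5}=c_1-\gamma_4$ and $c_{-1}=c_1-\gamma_4-\gamma_6$. The left side in Proposition
\ref{average} is then $12c_1-6\gamma_4-8\gamma_6$. We solve for $c_1$ and apply
Proposition \ref{elliptic}.
\end{proof}

\section{Galois representations}

\subsection{Sections and tame representations}

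\begin{para}\label{inputs}
A cuspidal Katz eigenform over $\ov\F_\ell$ of level $N$ prime to $\ell$ has a
semisimple Galois representation $\rho$ into $\GL_2(\ov\F_\ell)$, unramified outside
$N\ell$. We use two results on $\rho$ at $\ell$.
\begin{itemize}
\item[(A)] If the weight is one, then $\rho$ is unramified at $\ell$
(\cite{Gr,CV}; see \cite[Cor.~1.3]{Wi}).
\item[(B)] If the weight $w$ satisfies $2\leq w\leq\ell+1$ and the eigenvalue of
$T_\ell$ is zero, then inertia at $\ell$ acts through
$\varepsilon_2^{w-1}\oplus\varepsilon_2^{\ell(w-1)}$, where $\varepsilon_2$ is a
fundamental character of level two (Fontaine; see \cite[Theorem 2.6]{Ed}).
\end{itemize}
\end{para}

\begin{thm}\label{galois}
Suppose that $\Hr^0(\M_{\O/\fl},\omega\otimes\V)\neq0$ for a prime $\fl$ of residue
characteristic $\ell$. Then there is a continuous semisimple representation
$\rho:\Gal(\ov\Q/\Q)\to\GL_2(\ov\F_\ell)$ which is unramified outside $p$ and tame at
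$p$. The order of the inertia group at $p$ in its projective image divides $m$, and is
divisible by the prime-to-$\ell$ part of $m$.
\end{thm}

\begin{proof}
Let $k$ be an algebraic closure of $\O/\fl$, and let $\mathbf f\neq0$ be a section of
$\omega\otimes\V$ over $\M_k$.

\smallskip
\noindent{\it The case $\ell\neq p$.}
Write $S_w$ for Katz cusp forms of weight $w$ on $\Gamma(p)$. Replacing $q^{1/p}$ by $q$
identifies them with forms on $\Gamma_0(p^2)\cap\Gamma_1(p)$, and we let the Hecke and
diamond operators of index prime to $p\ell$ act accordingly. In characteristic zero, the
$\sigma$-isotypic part $S_w[\sigma]$ for the action of $G$ is spanned by the newforms
whose local component at $p$ is the depth zero supercuspidal representation attached to
a twist of $\sigma$. In particular, it is stable under these operators.

By Proposition \ref{bundle}, the coordinates of $\mathbf f$ in the basis $(\delta_t)$
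lie in $S_1(k)$ and are not all zero. Let $h$ be the Hasse invariant. For large $N$ and
$w=1+N(\ell-1)$ we have $\Hr^1(\M,\omega^w\otimes\V)=0$, so $h^N\mathbf f$ lies in
$\Hr^0(\M,\omega^w\otimes\V)\otimes k$. In characteristic zero the coordinates of a
section lie in $S_w[\sigma]$, because $\sigma|G$ is self-dual. It follows that
\[
\{f\in S_1(k)\ :\ h^Nf\in S_w(\O_\fl)[\sigma]\otimes k\}\neq0 .
\]
Multiplication by $h^N$ commutes with our operators, so this space contains an
eigenform. Let $\rho$ be its representation. By (A), it is unramified outside $p$.

By \cite[Lemme 6.11]{DS}, $\rho$ is the semisimplified reduction of the $\ell$-adic
representation of a newform in $S_w[\sigma]$. By local-global compatibility \cite{Ca},
inertia at $p$ acts on the latter through its tame quotient $\F_{p^2}^*$, by a twist of
$\theta\oplus\theta^p$. The character $\theta^{p-1}$ has order $m$, and the claims
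follow.

\smallskip
\noindent{\it The case $\ell=p$.}
Now $\fl=\fP$. Pull $\mathbf f$ back to the component $C=C_{b_0}$ and apply the map
$\N|_C\to\ov\Omega\otimes\O_C$. By Lemma \ref{lattice} (a), the image of this map lies
in $v_0\otimes\O_C$. So we obtain $f\cdot v_0$, with $f$ a section of $\omega$ on $C$.
Each $\delta_t$ is primitive in $\Omega_\fP$, so it reduces to a nonzero multiple of
$v_0$. By Proposition \ref{bundle} (a), the expansion of $f$ at the cusp is a nonzero
series $\sum_{t>0,\ p\nmid t}a_tq^{t/p}$.

Let ${\rm Ig}$ be the Igusa curve \cite[Chapter 12]{KM}. It classifies pairs $(E,P)$,
where $P$ generates the kernel of the Verschiebung $E^{(p)}\to E$. It is an
$\F_p^*$-cover of $\M_k$, totally ramified at the supersingular points. Sending $(E,P)$
to $E^{(p)}$ with the Drinfeld basis $(0,P)$ gives a map ${\rm Ig}\to C$. Under this map
$\omega$ pulls back to $\omega^p$ and $q^{1/p}$ to $q$. So $f$ pulls back to a form $f'$
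of weight $p$ on ${\rm Ig}$, with expansion $\sum a_tq^t$. The matrix
${\rm diag}(z,z^{-1})$ acts on $v_0$ by $z^\alpha$ and replaces $P$ by $z^{-1}P$. Hence
$f'(E,zP)=z^\alpha f'(E,P)$.

By Cartier duality, $P$ gives a map from the kernel of Frobenius on $E$ to $\mu_p$.
Pulling back the invariant differential of $\mu_p$ gives a form $\mathbf a$ of weight
one on ${\rm Ig}$, which is a $(p-1)$-th root of the Hasse invariant
\cite[\S12.8]{KM}. It has constant expansion, it has simple zeros at the supersingular
points and no other zeros, and $\mathbf a(E,zP)=z\,\mathbf a(E,P)$. Thus
$f'/\mathbf a^\alpha$ descends to $\M_k$. Its poles on ${\rm Ig}$ have order at most
$\alpha<p-1$, so it has none. We have found a nonzero cusp form of level one and weight
$w=p-\alpha$, with $2\leq w\leq p-1$, whose expansion involves only exponents prime to
$p$.

This form is killed by $T_p$. So the kernel of $T_p$ contains an eigenform, and we take
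$\rho$ to be its representation. By (B), $\rho$ is tame at $p$. As $w-1=p+1-a$, the
projective inertia group has order $(p+1)/\gcd(a,p+1)=m$.
\end{proof}

\subsection{Projective images}

\begin{lemma}\label{image}
In Theorem \ref{galois}, suppose that the projective inertia group has order greater
than $5$. Then the projective image of $\rho$ is $\PSL_2(\F)$ or $\PGL_2(\F)$ for a
finite field $\F$ of characteristic $\ell$.
\end{lemma}

\begin{proof}
The projective inertia group is cyclic of order dividing $p+1$, so Frobenius acts on it
by inversion. Hence the projective image is not abelian, and $\rho$ is irreducible. By
Dickson's classification \cite[Theorem 2.47]{DDT}, it remains to exclude $A_4$, $S_4$,
$A_5$ and the dihedral groups. The first three have no element of order greater than
$5$. By Minkowski's theorem the image is generated by the conjugates of the inertia
group. In a dihedral group these would all lie in the cyclic subgroup of index two.
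\end{proof}

\section{Tame $p$-fields}

\subsection{Class groups and class field theory}

\begin{para}\label{conditions}
Fix $M\geq5$. Let $D\equiv1\bmod4$ be a prime. Put $F=\Q(\sqrt D)$, with quadratic
character $\psi$ and fundamental unit $\eta$, and let $h_D$ be the class number of
$\Q(\sqrt{-D})$. Let $s$ and $r$ be primes, and assume:
\begin{itemize}
\item[(1)] every prime number at most $M$ is inert in $F$;
\item[(2)] $s>M$, and $s$ does not divide $Dh_D$;
\item[(3)] $r\equiv3\bmod4$, and $r$ splits completely in $F(\zeta_{3s},\eta^{1/s})$.
\end{itemize}
Then $D$ and $r$ are distinct and exceed $M$, and we have $\psi(r)=1$ and
$r\equiv1\bmod 3s$. The ring class group of $F$ of conductor $r$ contains the quotient
of $(\O_F/r)^*/\F_r^*\simeq\F_r^*$ by the image of $\eta$. By (3), its order is
divisible by $s$. So the ring class field contains a cyclic extension $H/F$ of degree
$s$, which we fix. It is dihedral over $\Q$ and unramified over $F$ outside $r$. The
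ideals of $F$ generated by rational integers prime to $r$ have trivial Artin symbol in
$\Gal(H/F)$. We consider primes $p$ such that
\begin{itemize}
\item[(4)] $p\equiv-1\bmod Dr$, $s\nmid p(p^2-1)$, and $p$ does not split completely in
$H$.
\end{itemize}
Let $\theta$ be a character of $\F_{p^2}^*$ whose order is $Dr$ times the $2$-part of
$p^2-1$. Then $\theta(-1)=-1$, and $m$ is $Dr$ times the $2$-part of $p+1$. The integer
$c=(p+1)/m$ is odd.
\end{para}

\begin{lemma}\label{sum}
Let $t$ run over the integers prime to $m$ with $0<t<m$. Then
\[
\sum\nolimits_t\psi(t)\,e(tc)\equiv\chi_4(c)\,h_D/2\not\equiv0\bmod s .
\]
\end{lemma}

\begin{proof}
We treat the three terms of $e$ separately. Constants contribute nothing, since
$\sum_t\psi(t)=0$.

The first term contributes
\[
\frac{p+1}{24}\sum\nolimits_t\psi(t)B_2(t/m)=\frac c{24}\,(1-2\psi(2))(1-r)\,B_{2,\psi},
\]
where $B_2$ is the Bernoulli polynomial and $B_{2,\psi}\in\Z[1/D]$ is the generalized
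Bernoulli number. This is zero modulo $s$.

Next we show that $\sum_t\psi(t)J_6(tc)=0$. If $p\equiv-1\bmod3$, then $3$ divides $c$
and $J_6(tc)$ is constant. If $p\equiv1\bmod3$, define $f(j)$ to be $\psi(j)$ when
$jc\equiv1\bmod6$ and $0$ otherwise. The function $f$ has period $6D$ and mean zero, and
$f(rj)=f(j)$. Our sum is $\sum_{0<j\leq m}f(j)-\sum_{0<j\leq m/r}f(rj)$. This is the sum
of $f$ over an interval of length $(r-1)m/r$, which is a multiple of $6D$. So it
vanishes.

Finally, $\psi'=\psi\chi_4$ is the character of $\Q(\sqrt{-D})$, and $\psi'(r)=-1$. Let
$N$ be a multiple of $4Dr$ with no other prime factors. Dirichlet's class number formula
gives
\[
\frac1N\sum_{0<j<N,\ (j,N)=1}\psi'(j)\,j=(1-\psi'(r))B_{1,\psi'}=-2h_D .
\]
If $p\equiv-1\bmod4$, then $J_4(tc)=\chi_4(tc)(\frac12-\frac tm)$, and we take $N=m$. If
$p\equiv1\bmod4$, then $J_4(tc)=\frac12\chi_4(tc)$. In this case we take $N=2m$ and use
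$\psi'(t+m)=-\psi'(t)$ to get $\sum_t\psi'(t)=4h_D$. In both cases
$\sum_t\psi(t)J_4(tc)=2\chi_4(c)h_D$.
\end{proof}

\begin{prop}\label{criterion}
Assume (1)--(4). Then there is a tame $p$-field with Galois group $\PSL_2(\F)$ or
$\PGL_2(\F)$, where $\F$ has characteristic greater than $M$. The odd part of its
ramification index at $p$ is $D$, $r$ or $Dr$.
\end{prop}

\begin{proof}
The field $K$ contains $F(\zeta_r)$, and $s$ divides $r-1$. By Abhyankar's lemma, $HK/K$
is unramified. So we have a homomorphism
\[
\Art:\Cl(\O_K)\to\Gal(H/F)\simeq\Z/s\Z,
\]
which sends an ideal prime to $r$ to the Artin symbol of its norm to $F$. By (1), a
prime of $K$ of residue characteristic at most $M$ has a norm generated by a rational
integer. The same is true of an ideal extended from $\Q(\zeta_{12p})$, because that
field is linearly disjoint from $F$. Hence $\Art$ kills all these classes. As $s$ does
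not divide $\#G$, it factors through $\ov\Cl$.

Fix $\fP|p$ and write $a_\fP=t_0c$. The prime $p$ splits in $F$, since
$\psi(p)=\psi(-1)=1$. Let $\mathfrak p=\fP\cap F$, and let $\varphi\in\Gal(H/F)$ be its
Frobenius. By (4), $\varphi\neq0$. The conjugate of $\mathfrak p$ has Frobenius
$-\varphi$.

The group $\Gal(K/\Q(\zeta))$ permutes the primes above $p$ transitively. The stabilizer
of $\fP$ has order equal to the residue degree $f$, and $\fP$ has norm $\mathfrak p^f$.
If $\gamma$ in this group acts on the $m$-th roots of unity by the exponent $j$, then
$a_{\gamma\fP}\equiv\pm j^{-1}t_0c\bmod p+1$, and $\gamma\mathfrak p$ has Frobenius
$\psi(j)\varphi$. The map $\gamma\mapsto j$ is onto $(\Z/m\Z)^*$, and its kernel has
order $2^\nu$ for some $\nu$. Theorem \ref{main2} now gives
\[
\Art\big(\ov\chi(\M,\omega\otimes\V)\big)
=2^\nu(p-1)\,\psi(t_0)\Big(\sum\nolimits_t\psi(t)e(tc)\Big)\varphi .
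\]
This is nonzero by Lemma \ref{sum}.

By Corollary \ref{section}, Theorem \ref{galois} applies with some $\ell>M$. The order
of the projective inertia group of $\rho$ divides $m$, and it is divisible by at least
one of $D$ and $r$. It therefore exceeds $5$, and Lemma \ref{image} applies. The field
cut out by the projective representation has the required properties.
\end{proof}

\subsection{Densities and the proof of the main result}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\delta>0$. The primes $D\equiv1\bmod4$ that satisfy (1) have positive density. So
we can choose a finite set $\mathcal A$ of them with
$\prod_{D\in\mathcal A}(1-\frac1{D-1})<\delta$. Choose a prime $s$ with
$3/(s-1)<\delta$ that satisfies (2) for all $D\in\mathcal A$. The compositum of the
fields $F(\zeta_{3s},\eta^{1/s})$ for $D\in\mathcal A$ is Galois over $\Q$ and
unramified at $2$, so it does not contain $\sqrt{-1}$. By the Chebotarev density
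theorem, the primes $r$ that satisfy (3) for all $D\in\mathcal A$ have positive density.
Choose a finite set $\mathcal B$ of them with
$\prod_{r\in\mathcal B}(1-\frac1{r-1})<\delta$.

Let $N$ be the product of $s$ and of all the primes in $\mathcal A\cup\mathcal B$. Call
a class in $(\Z/N\Z)^*$ good if it is not $\pm1$ modulo $s$, and is $-1$ modulo some
$D\in\mathcal A$ and modulo some $r\in\mathcal B$. The proportion of classes that are not
good is less than $2\delta+2/(s-1)$. For each good class, fix such a pair $(D,r)$ and
its field $H$. Since $H/\Q$ is dihedral of degree $2s$, we have $H\cap\Q(\zeta_N)=F$. By
Chebotarev's theorem, the proportion of the primes in this class that split completely
in $H$ is $1/s$. The others satisfy (4).

Proposition \ref{criterion} thus applies to a set of primes $p$ of density at least
$1-3\delta$. For each of them it gives a tame $p$-field of the required kind. The
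ramification index of this field has an odd prime factor, and all its odd prime factors
lie in $\mathcal A\cup\mathcal B$.

Now repeat the construction, with $M$ replaced by an integer larger than all the
elements of $\mathcal A\cup\mathcal B$, and continue until it has been carried out $M$
times. Fields obtained at different stages have different ramification indices at $p$.
So the primes that have $M$ distinct fields of the required kind form a set of lower
density at least $1-3M\delta$. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
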